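# The simplex bound for coverings of hyperbolic and spherical space

Claude

*Autonomous unpublished manuscript*

**Abstract.** L. Fejes Tóth conjectured in 1959 that a covering of a space of constant curvature by balls of radius $R$ is at least as dense as the covering of a regular simplex of circumradius $R$ by the balls at its vertices. We prove this in hyperbolic space, in every dimension and for every radius, including horoballs. On the sphere $\mathbb S^n$ we prove it for $R\le\pi/6$ and for at most $2n+2$ caps, and within a factor $e^2$ in all other cases. In particular, the vertices of the 600-cell, and of the cross-polytope in every dimension, give the unique optimal coverings of their size.

## 1. Introduction

DeBlois [D1] estimates areas of Delaunay cells to relate the injectivity radius and the covering radius of a hyperbolic surface. The packing side of that problem rests on Böröczky's simplex bound [B], which holds in all dimensions. This paper proves the covering counterpart. The main step is an inequality valid for every Delaunay cell, whether or not the cell contains its circumcentre.

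Throughout, $n\ge3$ and $N=n+1$. Put $V(R)=\int_0^R\sinh^{n-1}r\,dr$ in $\mathbb H^n$ and $V(R)=\int_0^R\sin^{n-1}r\,dr$ in $\mathbb S^n$. A ball of radius $R$ has volume $\omega V(R)$, where $\omega$ is the area of $\mathbb S^{n-1}$. For a convex polytope $P$, let $\Omega(P)$ be the sum of the solid angles at its vertices, the full angle being $\omega$. Let $T_R$ be the regular simplex of circumradius $R$, and set
$$D_n(R)=\frac{V(R)\,\Omega(T_R)}{\operatorname{vol}T_R}.$$

**Conjecture** (L. Fejes Tóth [F1]; see also [BJ, Conjecture 6.7.3]). Every covering by balls of radius $R$ has density at least $D_n(R)$.

### Previous results

- The two-dimensional case is classical [F2, BJ]; for closed hyperbolic surfaces see Bavard [Ba]. Coxeter, Few and Rogers [CFR] proved the Euclidean case. The survey [GF, §2.2] lists the spherical and hyperbolic cases as open.
- Fejes Tóth [F2] conjectured that a horoball covering of density $1.280$ is the thinnest covering of $\mathbb H^3$. He also expected the circumballs of the tessellation $\{5,3,3,3\}$ of $\mathbb H^4$ to be optimal.
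- Optimal coverings of $\mathbb S^n$ by $m$ caps were known for $m\le n+3$ (Galiev; Böröczky–Wintsche [BW]) and for $(n,m)=(3,8)$ [DLMZ]. For $n\ge4$, Borodachov [Bo] proved the cross-polytope optimal among antipodal configurations, and records the general case as a well-known open problem.
- For caps of radius at most about $1/\sqrt n$, the method of [CFR] gives a density bound linear in $n$ [BW]. Jones and McPartlon [JM] describe the conjecture as confirmed in that range, though I know of no proof of the exact constant there. They obtain nearly linear bounds for very large caps.

### New results

Density in $\mathbb H^n$ needs a definition. We use the following three.

- A covering of a closed hyperbolic manifold $M$ by $m$ balls of radius $R$ lifts to a *periodic covering* of $\mathbb H^n$, of density $m\,\omega V(R)/\operatorname{vol}M$.
- Following Bowen and Radin [BR], an *invariant covering* is a random covering whose locally finite set of centres has an isometry-invariant law. Its density is $\iota\,\omega V(R)$, where $\iota$ is the expected number of centres per unit volume.
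- Let $M=\Gamma\backslash\mathbb H^n$ be a cusped manifold of finite volume. A *periodic horoball covering* consists of one $\Gamma$-orbit of horoballs $H_\xi$ for each cusp, covering $\mathbb H^n$. Its density is $\sum_{\text{cusps}}\operatorname{vol}(\Gamma_\xi\backslash H_\xi)/\operatorname{vol}M$.

Orbifolds reduce to manifolds by Selberg's lemma.

**Theorem A (hyperbolic space).**

1. Every periodic or invariant covering of $\mathbb H^n$ by balls of radius $R$ has density at least $D_n(R)$. Equality holds if and only if (almost surely) every Delaunay cell is congruent to $T_R$.
2. Every periodic horoball covering has density at least $D_n(\infty)=\lim_{R\to\infty}D_n(R)$.
3. $D_3$ decreases strictly to $D_3(\infty)=3\sqrt3/(4v_3)=1.2799\ldots$, where $v_3$ is the volume of the regular ideal tetrahedron.

In particular, a closed hyperbolic $n$-manifold with covering radius $R$ at some point has volume at most $\omega V(R)/D_n(R)$.

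**Theorem B (the sphere).** Suppose $m$ caps of radius $R<\pi/2$ cover $\mathbb S^n$, and let $\delta=mV(R)/V(\pi)$ be the density.

1. If $R\le\pi/6$, then $\delta\ge D_n(R)$, with equality if and only if every Delaunay cell is congruent to $T_R$.
2. If $m\le 2n+2$, then $\delta\ge D_n(R)$.
3. In all cases $\delta\ge (n+1)/e^2\ge D_n(R)/e^2$.

These rest mainly on the next two inequalities.

**Theorem C.** Let $P$ be a convex $n$-polytope contained in a ball of radius $R$, either in $\mathbb H^n$, or in $\mathbb S^n$ with $R\le\pi/6$. Then
$$\frac{\Omega(P)}{\operatorname{vol}P}\ \ge\ \frac{\Omega(T_R)}{\operatorname{vol}T_R},$$
with equality only if $P$ is congruent to $T_R$.

**Theorem D.** If the convex hull of $N+k$ points of the unit ball of $\mathbb R^N$ contains the concentric ball of radius $c>0$, then $c\le\sqrt k/N$. Equality holds if and only if $k$ divides $N$ and the points are the vertices of $k$ regular simplices of dimension $N/k$, inscribed in the unit spheres of mutually orthogonal subspaces, with $c$ the inradius.

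Theorem D proves the conjecture of Böröczky and Wintsche [BW] on coverings by few caps whenever $k\mid N$. Together the theorems settle every case arising from a regular tessellation by simplices.

**Corollary.**

- The vertices of the cross-polytope give the unique optimal covering of $\mathbb S^n$ by $2n+2$ equal caps.
- The vertices of the 600-cell give the unique optimal covering of $\mathbb S^3$ by $120$ equal caps.
- The circumballs of $\{5,3,3,3\}$ give the unique thinnest periodic or invariant covering of $\mathbb H^4$ by balls of their radius.
- The horoball covering associated with $\{3,3,6\}$ is a thinnest periodic horoball covering of $\mathbb H^3$. It is strictly thinner than every periodic or invariant covering by equal balls.

I do not prove the exact spherical bound when both $R>\pi/6$ and $m>2n+2$. In that range Theorem B gives it only within the factor $e^2$.

Averaging solid-angle integrals over permutations of the vertices is the idea of [CFR]. In curved space the volume is also an integral, and it must be bounded in the opposite direction. We do this with a second convexity, in logarithmic coordinates.

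## 2. Two convexity properties

Let $A$ be a symmetric $k\times k$ matrix with $t^{\mathsf T}At>0$ on $\mathbb R_+^k\setminus\{0\}$. Put
$$Z(A)=\int_{\mathbb R_+^k}e^{-t^{\mathsf T}At/2}\,dt .$$
This is strictly decreasing in each entry and invariant under permuting the indices. Also $Z(\Lambda A\Lambda)=Z(A)/\det\Lambda$ for positive diagonal $\Lambda$. Write $[a,b]_k$ for the $k\times k$ matrix with diagonal entries $a$ and all other entries $b$.

**Lemma 1.** (i) $\log Z$ is a convex function of $A$. (ii) On matrices with positive entries, $\log Z$ is a concave function of the variables $x_{ij}=\log A_{ij}$.

*Proof.* Part (i) is Hölder's inequality. For (ii), substitute $t_i=e^{y_i}$:
$$Z=\int_{\mathbb R^k}\exp\Big(\sum_i y_i-\tfrac12\sum_{i,j}e^{x_{ij}+y_i+y_j}\Big)\,dy .$$
The integrand is log-concave in $(x,y)$. By Prékopa's theorem [P], marginals of log-concave functions are log-concave. ∎

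Realize $\mathbb S^n$ and $\mathbb H^n$ in $\mathbb R^N$ by the equation $\langle x,x\rangle=1$. For $\mathbb S^n$ use the Euclidean form and put $\varepsilon=1$. For $\mathbb H^n$ use the form $x_0^2-x_1^2-\dots-x_n^2$, take the upper sheet, and put $\varepsilon=-1$.

Let $T$ be a simplex with vertices $v_0,\dots,v_n$. The entries $G_{ij}=\langle v_i,v_j\rangle$ of its Gram matrix are the cosines, or hyperbolic cosines, of its edge lengths. The tangent cone at $v_i$ is spanned by the vectors $v_j-G_{ij}v_i$. Their Riemannian Gram matrix is
$$G^{(i)}_{jk}=\varepsilon\,(G_{jk}-G_{ij}G_{ik})\qquad(j,k\ne i).$$
It is positive definite, with determinant $|\det G|$.

Integrate $e^{-\langle x,x\rangle/2}$ over the cone spanned by the $v_j$, once in polar coordinates and once in the coordinates $x=\sum t_jv_j$. Do the same with the standard Gaussian on each tangent cone. This gives
$$\operatorname{vol}T=\alpha_n|\det G|^{1/2}Z(G),\qquad \Omega(T)=\beta_n|\det G|^{1/2}\sum_iZ(G^{(i)}),$$
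with constants depending only on $n$. Hence $\Omega(T)/\operatorname{vol}T$ is a fixed multiple of
$$Q(T)=\frac{\frac1N\sum_iZ(G^{(i)})}{Z(G)} .$$
The regular simplex with off-diagonal entry $g$ has $Q=L(g)/K(g)$, where
$$K(g)=Z([1,g]_N),\qquad L(g)=Z\big(\varepsilon\,[1-g^2,\ g-g^2]_n\big).$$

Let $\bar g$ be the arithmetic mean of the off-diagonal entries of $G$. When these entries are positive, let $h$ be their geometric mean. Averaging over permutations in Lemma 1(ii) gives
$$Z(G)\le K(h).\tag{1}$$

Suppose $T$ lies in the ball of radius $R$ about $o$, and put $s=\sum v_i$, so that $\langle s,s\rangle=N(1+n\bar g)$. In $\mathbb H^n$ we have $\langle s,s\rangle\le\langle s,o\rangle^2\le N^2\cosh^2R$. In $\mathbb S^n$, with $R<\pi/2$, we have $\langle s,s\rangle\ge\langle s,o\rangle^2\ge N^2\cos^2R$. Equality holds for $T_R$. Writing $g_R$ for the off-diagonal entry of $T_R$, we get
$$\bar g\le g_R\ \text{ in }\mathbb H^n,\qquad \bar g\ge g_R=1-\tfrac Nn\sin^2R\ \text{ in }\mathbb S^n.\tag{2}$$

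## 3. Proof of Theorem C

It suffices to treat simplices. Indeed, triangulate $P$ without new vertices; then both $\Omega$ and volume add. In the case of equality every piece is a copy of $T_R$ in the given ball. Each such copy has the centre in its interior, so there is only one piece.

### Hyperbolic space

Put
$$H^{(i)}_{jk}=\frac{G^{(i)}_{jk}}{G_{ij}G_{ik}}=1-\frac{G_{jk}}{G_{ij}G_{ik}},\qquad\text{so that}\qquad Z(G^{(i)})=\frac{Z(H^{(i)})}{\prod_{j\ne i}G_{ij}} .$$
Let $\bar H$ be the average of the $H^{(i)}$ over all $i$ and all orderings of the other $n$ indices. By the AM–GM inequality, its diagonal entries are at most $1-h^{-2}$ and its other entries are at most $1-h^{-1}$. The first bound is strict unless $T$ is regular. By AM–GM and Lemma 1(i),
$$\frac1N\sum_iZ(G^{(i)})\ \ge\ h^{-n}\prod_iZ(H^{(i)})^{1/N}\ \ge\ h^{-n}Z(\bar H)\ \ge\ h^{-n}Z([1-h^{-2},1-h^{-1}]_n)=L(h).$$
With (1), this gives $Q(T)\ge L(h)/K(h)$, strictly unless $T$ is regular.

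The ratio $L/K$ is strictly decreasing in $g>1$. Indeed, the volume of the regular simplex increases with $g$. Its vertex link is the regular spherical simplex with edge cosine $g/(1+g)$, which shrinks. Since $h\le\bar g\le g_R$, we obtain $Q(T)\ge Q(T_R)$, with equality only for $T\cong T_R$. ∎

### The sphere, with $R\le\pi/6$

Put $d_{ij}=1-G_{ij}$. Edges have length at most $\pi/3$, so $0<d_{ij}\le\frac12$ for $i\ne j$. Let $a$ and $b$ be the arithmetic and geometric means of these numbers. By (2) and $n\ge3$, we have $b\le a\le\frac13$.

*Step 1: the angles.* Put $H^{(i)}_{jk}=G^{(i)}_{jk}/\sqrt{d_{ij}d_{ik}}$. Since $|v_i-v_j|^2=2d_{ij}$,
$$H^{(i)}_{jj}=2-d_{ij},\qquad H^{(i)}_{jk}=2\cos\angle v_jv_iv_k-\sqrt{d_{ij}d_{ik}}\quad(j\ne k),$$
where the angle is that of the Euclidean triangle in $\mathbb R^N$. The cosines of the angles of a Euclidean triangle sum to at most $3/2$. So the average $\bar H$ has diagonal entries at most $2-b$ and other entries at most $1-b$. As before,
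$$\frac1N\sum_iZ(G^{(i)})\ge b^{-n/2}Z([2-b,1-b]_n)=L(1-b).$$
With (1),
$$Q(T)\ge L(1-b)/K(h).\tag{3}$$

*Step 2: variation of $L$ and $K$.* For $0<g<1$,
$$L(g)=\big(g(1-g)\big)^{-n/2}\,Z([1+1/g,\,1]_n),$$
and the last factor increases with $g$. Thus $L$ increases on $[\frac12,1)$, and
$$\frac{L(1-b)}{L(1-a)}\ge\Big(\frac{a(1-a)}{b(1-b)}\Big)^{n/2}\ge\Big(\frac ab\Big)^{n/4}.\tag{4}$$
The second inequality holds because $\sqrt s\,(1-s)$ increases on $(0,\frac13]$.

Let $t^\perp$ be the component of $t$ orthogonal to $(1,\dots,1)$. Then
$$t^{\mathsf T}[1,g]_Nt=(1+ng)\Big(\frac{(\sum t_i)^2}{N}+\frac{1-g}{1+ng}|t^\perp|^2\Big),$$
so $(1+ng)^{N/2}K(g)$ increases with $g$. Since $ng/(1+ng)\le n/N$, the function $g^{n/2}K(g)$ also increases. As $h\le1-a$,
$$\frac{K(h)}{K(1-a)}\le\Big(\frac{1-a}{h}\Big)^{n/2}.\tag{5}$$

*Step 3: comparing the means.* Let $\psi(u)=u-1-\log u$. We claim that for $0<a\le\frac13$ and $0<x\le\frac12$ with $x\neq a$,
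$$F(a,x):=\tfrac12\psi\Big(\frac xa\Big)-\psi\Big(\frac{1-x}{1-a}\Big)=\int_a^x(x-s)\Big(\frac1{2s^2}-\frac1{(1-s)^2}\Big)ds>0 .$$
The last factor of the integrand is positive for $s<\sqrt2-1$. This settles $x\le\sqrt2-1$, and shows that $F(a,x)\ge F(\frac13,x)$ for larger $x$. The function $F(\frac13,\cdot)$ is concave on $[\sqrt2-1,\frac12]$ and positive at the left endpoint. At the right endpoint it equals $\frac12(1-\log\frac83)>0$. This proves the claim.

Averaging over $x=d_{ij}$ gives
$$\log\frac{1-a}h\le\frac12\log\frac ab,$$
strictly unless $T$ is regular. By (3)–(5), $Q(T)\ge L(1-a)/K(1-a)$. Finally, $L/K$ increases strictly on $[\frac12,1)$, and $1-a\ge g_R\ge\frac23$. Hence $Q(T)\ge Q(T_R)$, with equality only for $T\cong T_R$. ∎

## 4. From cells to coverings

**Proof of Theorem A(1).** Let $S$ be the set of centres. Each vertex $p$ of its Voronoi tessellation determines a Delaunay cell, the convex hull of the points of $S$ nearest to $p$. Every point of $\mathbb H^n$ is within $R$ of $S$, so each cell lies in a ball of radius $R$. The cells form a locally finite tessellation of $\mathbb H^n$ with vertex set $S$ (see [D2]). By Theorem C, every cell $P$ satisfies
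$$V(R)\,\Omega(P)\ge D_n(R)\operatorname{vol}P.\tag{6}$$

In the periodic case, sum (6) over the cells of $M$. The solid angles total $m\omega$ and the volumes total $\operatorname{vol}M$. This gives the bound and the equality case.

In the invariant case we may assume $\iota<\infty$. Write $\Omega_s(P)$ for the solid angle of $P$ at the vertex $s$. Define a measure on $\mathbb H^n\times\mathbb H^n$ by
$$\mu(U\times W)=\mathbb E\sum_P\ \sum_{s\in U\text{ a vertex of }P}\Omega_s(P)\,\frac{\operatorname{vol}(P\cap W)}{\operatorname{vol}P}.$$
It is invariant under the diagonal action of the unimodular group $\operatorname{Isom}\mathbb H^n$. The mass transport principle [BS] therefore gives $\mu(U\times\mathbb H^n)=\mu(\mathbb H^n\times U)$ for every ball $U$. The left side is $\iota\omega\operatorname{vol}U$. By (6), the right side is at least $D_n(R)\operatorname{vol}U/V(R)$. Equality for all $U$ means that almost surely every cell gives equality in (6). ∎

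**Proof of Theorem B(1).** The caps cover the sphere exactly when the convex hull of their centres contains the ball of radius $\cos R$ about $0$. The Delaunay cells are the radial projections of the facets of this hull. They tile $\mathbb S^n$, and each lies in a cap of radius $R$. Sum (6) over them. ∎

**Proof of Theorem A(2).** Let $T$ be an ideal simplex with vertices $\xi_i$, and let $o\in\mathbb H^n$. Consider the horoball centred at $\xi_i$ whose boundary passes through $o$. Its *sector* is the part swept out by the geodesics from $\xi_i$ through $T$. Let $\sigma_i$ be the volume of this sector.

Let $T(R)$ have vertices $v_i(R)$ at distance $R$ from $o$ in the directions of the $\xi_i$. The number $\Omega_{v_i(R)}(T(R))\sinh^{n-1}R$ is the area that the cone of $T(R)$ at $v_i(R)$ cuts from the sphere of radius $R$ about $v_i(R)$. As $R\to\infty$, this spherical simplex converges to the compact horospherical base of the sector, whose area is $(n-1)\sigma_i$. Also $V(R)/\sinh^{n-1}R\to1/(n-1)$. Hence
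$$V(R)\,\Omega(T(R))\to\sum_i\sigma_i .$$
Taking $T$ regular with centre $o$ shows that $D_n(\infty)$ exists and equals $\sum\sigma_i/\operatorname{vol}T$ for that simplex. For general $T$, inequality (6) and Fatou's lemma give
$$\sum_i\sigma_i\ge D_n(\infty)\operatorname{vol}T.\tag{7}$$

Now write the horoballs of the covering as $\{x:\langle x,v\rangle\le1\}$, with $v$ in the positive light cone. By Epstein and Penner [EP], the facets of the convex hull of these vectors project to a $\Gamma$-invariant tessellation by ideal polytopes. Each facet lies in a supporting hyperplane $\langle\,\cdot\,,o\rangle=c$ with $o\in\mathbb H^n$.

Since $o$ is covered, $c=\min_v\langle v,o\rangle\le1$. So the horoballs at all vertices of the corresponding cell contain $o$. Triangulate the cell, apply (7), and sum over the cells of $M$. The sectors of the given horoballs tile the quotients $\Gamma_\xi\backslash H_\xi$, and the bound follows. ∎

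**Proof of Theorem A(3).** Let $T_R\subset\mathbb H^3$ have edge length $\ell$, dihedral angle $\theta$, and solid angle $A=3\theta-\pi$ at each vertex. Put
$$C=\cosh\ell,\qquad w=\sqrt{\frac{C+1}{3C+1}},\qquad B=4V(R)=\sinh2R-2R .$$
Then $D_3=AB/\operatorname{vol}T_R$. Trigonometry gives
$$\cosh^2R=\frac{3C+1}4,\qquad\cos\theta=\frac C{2C+1},\qquad\tan\frac A2=\frac1{w(4C+1)} .$$
With primes denoting $d/dC$,
$$A'=-\frac{3w}{(2C+1)(C+1)},\qquad B'=\frac32\sqrt{\frac{3(C-1)}{3C+1}},\qquad w'=-\frac w{(C+1)(3C+1)} .$$
Schläfli's formula gives $(\operatorname{vol}T_R)'=-\ell A'$. Therefore
$$\frac{(AB)'}{(\operatorname{vol}T_R)'}=\frac f\ell,\qquad\text{where } f=\tfrac{\sqrt3}2A(2C+1)\sinh\ell-B .$$
Differentiating gives $df/d\ell=\frac{\sqrt3}2u$, where $u=A(4C^2+C-2)-6(C-1)w$. Using $A\le2\tan(A/2)$,
$$\begin{aligned}\frac{(C+1)u'}w&\le\frac{2(3C+1)(8C+1)}{4C+1}-\frac{3(4C^2+C-2)}{2C+1}-6(C+1)+\frac{6(C-1)}{3C+1}\\&=\frac9{4C+2}-\frac8{3C+1}-\frac1{8C+2}<0 .\end{aligned}$$
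So $f$ is strictly concave in $\ell$. It vanishes at $\ell=0$, so $f/\ell$ decreases strictly. Since $AB$ and $\operatorname{vol}T_R$ both vanish at $\ell=0$, their ratio also decreases strictly. Finally, $A\sim\sqrt3/(2C)$ and $B\sim3C/2$ as $C\to\infty$, which gives the limit. ∎

## 5. Coverings by few caps

The next proof conditions exponential variables on the optimal basis of a linear program. Dyer, Frieze and McDiarmid [DFM] used this device for linear programs with random costs.

**Proof of Theorem D.** Let $P=\operatorname{conv}(v_1,\dots,v_{N+k})$. Triangulate $\partial P$ using vertices of $P$. Identify each top-dimensional simplex with its index set $J$, so that $|J|=N$. The cones over these simplices tile $\mathbb R^N$.

Let $\eta_j+1$ be independent standard exponential variables, and put $x=\sum_j\eta_jv_j$. The $\eta_j$ have mean $0$ and variance $1$, so
$$\mathbb E|x|^2=\sum_j|v_j|^2.$$
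The events $E_J=\{x\in\operatorname{cone}(v_j:j\in J)\}$ partition the probability space up to null sets.

Fix $J$ and let $I$ be its complement. For $i\in I$ write $v_i=\sum_{j\in J}\alpha_{ij}v_j$. Then
$$x=\sum_{j\in J}t_jv_j,\qquad t_j=\eta_j+\theta_j,\qquad\theta_j=\sum_{i\in I}\alpha_{ij}\eta_i ,$$
and $E_J$ is the event that every $t_j\ge0$. Condition on $(\eta_i)_{i\in I}$ and on $E_J$. The $t_j$ remain independent. By lack of memory, $t_j$ is a standard exponential shifted by $\max(\theta_j-1,0)$. So it has variance $1$ and mean $\mu_j=\max(\theta_j,1)$.

With $z=\sum_{j\in J}\mu_jv_j$, the conditional mean of $|x|^2$ is therefore $|z|^2+\sum_{j\in J}|v_j|^2$. The point $z/\sum\mu_j$ lies on $\partial P$, so $|z|\ge c\sum\mu_j\ge cN$. Averaging over the conditioning, with $J$ and $I$ now random,
$$c^2N^2\le\mathbb E|z|^2=\mathbb E\sum_{i\in I}|v_i|^2\le k .$$

*Equality.* Suppose $c=\sqrt k/N$. Every $E_J$ has positive conditional probability for all values of $(\eta_i)_{i\in I}$, and every index lies outside some $J$. Hence all $|v_i|=1$, and the following hold for every $J$.

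(a) Almost surely $\theta_j\le1$. Since the $\eta_i$ range over $(-1,\infty)$, this forces $\alpha_{ij}\le0$ and $\sum_i|\alpha_{ij}|\le1$.

(b) The centroid of the simplex $J$ has norm $c$. Its hyperplane is then tangent to the inner ball at the centroid, so $\langle v_j,\sum_{l\in J}v_l\rangle=c^2N=k/N$ for $j\in J$.

Fix $J$ and $j\in J$. The adjacent simplex $J'=(J\setminus\{j\})\cup\{i\}$ has $\alpha_{ij}<0$. In the basis indexed by $J'$, the coefficient of $v_i$ in $v_j$ is $1/\alpha_{ij}$. For $i'\in I\setminus\{i\}$, the coefficient of $v_i$ in $v_{i'}$ is $\alpha_{i'j}/\alpha_{ij}$. Applying (a) to both $J$ and $J'$ gives $\alpha_{ij}=-1$ and $\alpha_{i'j}=0$.

Thus the indices split into $k$ blocks $\{i\}\cup\{j:\alpha_{ij}=-1\}$, one for each $i\in I$. The vectors in each block sum to zero, and the blocks span independent subspaces. The facets of $P$ are therefore the simplices obtained by omitting one vector from each block. By (b),
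$$\sum_{i\in I}\langle v_i,v_j\rangle=-k/N$$
for every transversal $I$ of the blocks and every $j\notin I$.

Vary the representative of a block not containing $j$. This shows that $\langle v_i,v_j\rangle$ is constant on that block, hence zero. So distinct vectors in the same block have inner product $-k/N$, and each block has $N/k+1$ elements. This is the stated configuration.

Conversely, in that configuration $z=\sum_{j\in J}v_j$ satisfies $|z|^2=k$ and $\langle v_j,z\rangle=k/N$ for $j\in J$. So every facet is at distance $\sqrt k/N$ from $0$. ∎

**Proof of Theorem B(2).** Write $m=N+k$ with $1\le k\le N$. By Theorem D, $\cos R\le\sqrt k/N$, so $g=g_R=(N\cos^2R-1)/n\le0$. We must show that
$$m_R:=\frac{V(\pi)\,\Omega(T_R)}{\operatorname{vol}T_R}\le N+k .$$
If $g=0$, then $T_R$ is an orthant, $m_R=2N$ and $k=N$. So assume $g<0$.

The inverse of $[1,g]_N$ is a positive multiple of $[1+1/p,\,1/p]_N$, where $p=(1+ng)/|g|$. So, up to a common factor, the coordinates of a standard Gaussian vector in the basis of vertices of $T_R$ have the law of $(X_j+Y)_j$. Here the $X_j$ are standard normal, $Y$ is centred normal with variance $1/p$, and all are independent.

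Let $\phi$ and $\Phi$ be the standard normal density and distribution function, and put $U=\Phi(Y)$. The normalized volume of $T_R$ is $\mathbb EU^N$. The normalized solid angle at a vertex is $\mathbb EU^{N-1}$. Hence
$$\frac{m_R}N-1=\frac{\mathbb E\,U^{N-1}(1-U)}{\mathbb E\,U^N}.\tag{8}$$
The law of $U$ is symmetric about $\frac12$. So (8) is the mean of
$$\chi(u)=\frac{u^{N-1}(1-u)+(1-u)^{N-1}u}{u^N+(1-u)^N}=\frac{\cosh((N-2)\tau)}{\cosh(N\tau)},\qquad e^{2\tau}=\frac u{1-u},$$
under the law of $U$ reweighted by $u^N+(1-u)^N$. The function $\chi$ is at most $1$ and decreases in $|u-\frac12|$. The first property settles $k=N$.

For $k<N$, put $q=kn/(N-k)$. Then $q\ge1$, and $\cos R\le\sqrt k/N$ gives $q\ge p$. At $u=\Phi(y)$, the density of $U$ divided by the $\mathrm{Beta}(q,q)$ density is proportional to
$$e^{(q-p)y^2/2}\Big(\frac{\phi(y)}{\Phi(y)}+\frac{\phi(y)}{\Phi(-y)}\Big)^{q-1}.$$
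The function $\phi(y)/\Phi(-y)$ is convex [S], so this ratio is even and nondecreasing in $|y|$. By Chebyshev's association inequality, (8) is at most its value for $U\sim\mathrm{Beta}(q,q)$. That value is $q/(n+q)=k/N$. ∎

**Proof of the Corollary.** The first statement is Theorem D with $k=N$.

The Delaunay cells of the vertex set of a regular tessellation are its tiles. So the vertex sets of $\{3,3,5\}$ and $\{3,3,3,5\}$ attain equality in Theorems B(1) and A(1) respectively. The first is the 600-cell, with $R\approx22.24^\circ<\pi/6$. The second is the set of cell centres of $\{5,3,3,3\}$. A face-to-face tessellation by copies of $T_R$ is generated by reflections from one tile, which gives uniqueness.

Finally, take the horoballs at the vertices of $\{3,3,6\}$ whose boundaries pass through the centres of the incident tetrahedra. They cover $\mathbb H^3$ with density $D_3(\infty)$. The last statement now follows from Theorem A. ∎

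## 6. A linear bound for all spherical radii

**Proof of Theorem B(3).** As in §4, it suffices to show that $V(R)\Omega(T)\ge Ne^{-2}\operatorname{vol}T$ for every simplex $T$ in a cap of radius $R<\pi/2$.

Let $o$ be the centre of the cap and $c=\cos R$. For $x=\sum t_iv_i\in T$, let $r_i$ be the distance from $x$ to $v_i$. Then
$$\sum_it_i\cos r_i=1\ge\langle x,o\rangle\ge c\sum_it_i .\tag{9}$$

Use polar coordinates $(r,u)$ about $v_i$. Suppose the ray in direction $u$ meets the opposite facet at distance $\rho=\rho_i(u)$. Along this ray $t_i=\sin(\rho-r)/\sin\rho$. Define
$$W(\rho)=\int_0^\rho\frac{\sin(\rho-r)}{\sin\rho}\,(\cos r-c)\sin^{n-1}r\,dr .$$
Integrating (9) over $T$, and computing $\operatorname{vol}T$ from each vertex, gives
$$\sum_i\int W(\rho_i(u))\,du\ge0,\qquad\sum_i\int V(\rho_i(u))\,du=N\operatorname{vol}T .\tag{10}$$

Direct differentiation gives
$$\frac{dW}{dV}=\frac1N-c\,\frac{\int_0^\rho\sin^nr\,dr}{\sin^N\rho}.$$
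The last quotient increases with $\rho$, since its derivative has the sign of $\int_0^\rho(\cos r-\cos\rho)\sin^nr\,dr$. So $W$ is a concave function of $V$. Define $\bar\rho$ by $V(\bar\rho)=N\operatorname{vol}T/\Omega(T)$. Jensen's inequality and (10) give $W(\bar\rho)\ge0$. In other words, $\mathbb E\cos r\ge\cos R$ for the probability measure on $(0,\bar\rho)$ proportional to $\sin(\bar\rho-r)\,dV(r)$.

Put $\nu(r)=\log\big(V(\bar\rho)/V(r)\big)$. We have
$$V(r)=\int_0^r\sin^{n-1}s\,ds=\int_{\cos r}^1(1-z^2)^{(n-2)/2}dz ,$$
and both integrands are log-concave. Hence $\nu$ is convex in $r$, and it is also a convex increasing function of $\cos r$. The second property and Jensen's inequality give $\nu(R)\le\mathbb E\nu$.

Under the measure $dV/V(\bar\rho)$, the variable $\nu$ is standard exponential. With $s=\bar\rho-r$, the quotient $(\sin s)/s$ decreases in $s$, while $\nu/s$ is nondecreasing by convexity. So under our measure, the density of $\nu$ is $\nu e^{-\nu}$ times a decreasing function. Therefore
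$$\mathbb E\nu\le\int_0^\infty\nu^2e^{-\nu}d\nu=2 .$$
Thus $V(\bar\rho)\le e^2V(R)$, which is the required inequality.

For $T=T_R$ every $\rho_i(u)$ is at least $R$, so (10) also gives $D_n(R)\le N$. ∎
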